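\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\MS}{\operatorname{SS}}
\newcommand{\rH}{\widetilde{\mathrm H}}
\newcommand{\sH}{\mathcal H}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Persistent Homology and concurrent normals of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a convex body in $\R^n$, with no assumption on its boundary. The concurrent normals conjecture predicts an interior point lying on normals from $2n$ boundary points. We show that for $n\geq 4$ some interior point lies on at least $8$ normals, and that for $n\geq 5$ some point of $\R^n$ lies on at least $10$. The previous bound for arbitrary bodies was $6$. The first result settles the conjecture in dimension four, where it was known for $C^{1,1}$ boundaries. The second gives the conjectured, sharp number in dimension five, although we place the point inside $K$ only under an extra hypothesis. Both follow from an alternation theorem for the barcodes of the support functions of the translates of $K$.
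\end{abstract}
\maketitle

\section{Introduction}

A normal of a convex body $K\subseteq\R^n$ is a line through a boundary point, its \emph{foot}, which is perpendicular to a supporting hyperplane at that point. Write $N(y)$ for the number of feet of normals through $y$. For an ellipsoid with distinct axes the largest value of $N$ is $2n$. Can another body do with fewer? The \emph{concurrent normals conjecture} \citep[Problem A3]{cfg} asserts that every $K$ has an interior point $y$ with $N(y)\geq 2n$.

Throughout, $K$ is an arbitrary compact convex set with non-empty interior. We prove (Theorems~\ref{thm:eight} and~\ref{thm:ten}) that
\[
\sup_{y\in\Int K}N(y)\geq 8\quad\text{if } n\geq 4,
\qquad\qquad
\sup_{y\in\R^n}N(y)\geq 10\quad\text{if } n\geq 5.
\]
For $n=4$ the first inequality is the full conjecture. For $n=5$ the second gives the conjectured number but falls short of the conjecture in one respect: the point might lie outside $\Int K$. It can be taken inside when $\partial K$ is $C^2$ and its nearest centres of curvature are interior to $K$ (Corollary~\ref{cor:inside}).

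The normals through $y$ correspond to the critical points of the support function $f_y$ of $K-y$ on the unit sphere, so we look for a function $f_y$ whose barcode has many bars. One step of our argument parallels the mechanism by which \citet{lb} identify components of fibers of Persistent Homology with orbits of diffeomorphisms, building on \citet{mather} and \citet{cerf}. The endpoints of bars are critical values, and a variation of the function which is trivial at the critical points can be undone by moving the domain. We prove a version of this for the non-smooth functions $f_y$ (Proposition~\ref{prop:stability}). Informally, it says that an endpoint carried by a single critical point $u$ depends on $y$ with gradient $-u$; compare \citet{lot}. A point of the sphere is never a convex combination of other points of the sphere. One therefore expects that, when a bar is as long as possible, each of its ends abuts another bar. Our main tool (Theorem~\ref{thm:main}) is a rigorous form of this alternation principle for a whole range of degrees at once. Its proof uses the microsupport of sheaves \citep{ks}, whose link with barcodes is developed by \citet{ks18}, and follows the pattern of the separation theorem of \citet{tamarkin}; see also \citet{gs}.

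The conjecture is elementary for $n=2$ and was proved for $n=3$ by \citet{heil79,heil85}. His argument starts from the minimal spherical shell, whose alternation property is the model for Theorem~\ref{thm:main}. \citet{pardon} proved the case $n=4$ for $C^{1,1}$ boundaries by studying spaces of Morse functions. For arbitrary bodies with $n\geq 4$, and for smooth bodies with $n\geq 5$, the best earlier bound we know of is six, whether or not the point is required to be interior. Refinements of that bound along a given normal are due to \citet{mm} and \citet{gp}, and \citet{dre} discuss the problem from a symplectic viewpoint. Polytopes behave differently: they always have an interior point on $2n+2$ normals \citep{nps}, and on $2n+4$ if they are simple and generic and $n\geq 3$ \citep{np}.

\section{Stability of sub level-sets}

We fix a convex body $K\subseteq\R^n$ of diameter $\Delta$, with $n\geq2$. Let $\Sph$ be the unit sphere, of dimension $d=n-1$, and let $X=\R^n\times\R$. For $z=(y,t)\in X$ we set
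\[
f_y(u)=\max_{x\in K}\ip{x-y}{u},\qquad S_z=\{u\in\Sph\mid f_y(u)\leq t\},
\]
\[
\Crit(z)=\{u\in\Sph\mid f_y(u)=t,\ y+tu\in K\}.
\]
Thus $u\in\Crit(y,t)$ means that $y+tu$ is a boundary point with outer normal $u$. We then call $u$ a \emph{critical point} of $f_y$, with \emph{critical value} $t$ and foot $y+tu$. This is a closed condition on $(u,y,t)$.

Note that $\min f_y>0$ exactly when $y\in\Int K$. If $y\notin\partial K$, then distinct critical points have distinct feet, because $0$ is not a critical value and $f_y(u)+f_y(-u)>0$. If $N(y)<\infty$, then $f_y$ has finitely many critical values, and $\Crit(y,t)$ is finite for $t\neq0$.

Suppose $u$ is not critical. Then $y+f_y(u)u$ lies in the supporting hyperplane with outer normal $u$, but outside the face $K_u$ in which this hyperplane meets $K$. Hence some $\xi\perp u$ satisfies $\max_{x\in K_u}\ip{x-y}{\xi}<0$. This maximum is the one-sided derivative of $f_y$ at $u$ along $\xi$. It is convex in $\xi$ and upper semicontinuous in $(u,\xi)$. A partition of unity therefore gives:
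\begin{itemize}
\item[(D)] If a compact set $P\subseteq\Sph$ contains no critical point of $f_y$, there is a smooth vector field on $\Sph$ along which $f_y$ decreases at rate at least $2$ in a neighborhood of $P$.
\end{itemize}
In particular local minima are critical. If $[t,t']$ contains no critical value, then $S_{(y,t')}$ deformation retracts onto $S_{(y,t)}$.

We use reduced \v Cech cohomology $\rH^*$ over a field $\Bbbk$, with $\rH^{-1}(\emptyset)=\Bbbk$. By its continuity on decreasing families of compact sets,
\begin{equation}\label{eq:cont}
\rH^*(S_{(y,t)})=\varinjlim_{c\downarrow0}\rH^*(S_{(y,t+c)}).
\end{equation}
So $\rH^*(S_{(y,t')})\to\rH^*(S_{(y,t)})$ is an isomorphism whenever $(t,t']$ contains no critical value.

For $w=(v,s)\in X$ put $\ell_w(u)=\ip vu+s$, so that $S_{z+w}=\{f_y-t\leq\ell_w\}$. The main result of this section says that only the values of $\ell_w$ near $\Crit(z)$ matter. It plays the role of the stability statement in \citet[Section~2]{lb}.

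\begin{proposition}\label{prop:stability}
Let $z=(y,t)$, and let $\chi:\Sph\to[0,1]$ be smooth and equal to $1$ near $\Crit(z)$. If $\varepsilon>0$ is small enough and $w=(v,s)$ satisfies $|v|+|s|\leq\varepsilon$, then both $S_{z+w}$ and $\{f_y-t\leq\chi\ell_w\}$ deformation retract onto their intersection.
\end{proposition}

\begin{proof}
Apply (D) to $P=f_y^{-1}(t)\cap\overline{\{\chi<1\}}$, obtaining a vector field and an open set $O\supseteq P$. Choose an open set $O'\supseteq P$ and $\delta>0$ such that trajectories starting in $O'$ stay in $O$ for time $\delta$. For small $\varepsilon<\delta$, both $g=f_y-t-\ell_w$ and $g'=f_y-t-\chi\ell_w$ decrease at rate at least $1$ in $O$.

Suppose $u$ belongs to exactly one of $\{g\leq0\}$ and $\{g'\leq0\}$. Then $\chi(u)<1$, and $f_y(u)-t$ lies between $\ell_w(u)$ and $\chi(u)\ell_w(u)$. Hence $0<\max(g,g')(u)\leq\varepsilon$, and $u\in O'$ if $\varepsilon$ is small. The trajectory of $u$ thus reaches the intersection at a first time $T(u)\leq\max(g,g')(u)$, without leaving the set in which it started. Put $T=0$ on the intersection. This bound and the strict decrease of $\max(g,g')$ make $T$ continuous. Flowing for time $T$ gives both retractions.
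\end{proof}

We also need two consequences of convexity. Put
\[
m(y)=\max f_y=\max_{x\in K}|x-y|,\qquad \theta(y)=\sqrt{\max(m(y)^2-\Delta^2,0)}.
\]
Considering the cases $m(y)\leq\Delta$ and $m(y)>\Delta$ separately, we get
\begin{equation}\label{eq:window}
m(y)-\theta(y)\leq\min\big(\Delta,\ \Delta^2/m(y)\big).
\end{equation}

\begin{proposition}\label{prop:convex}
Let $y\in\R^n$.
\begin{itemize}
\item[(a)] If $t_1<t_2$ and $x\in\conv\Crit(y,t_1)\cap\conv\Crit(y,t_2)$, then $|x|<1$ and $t_1>0$.
\item[(b)] If $t<\theta(y)$, then $\rH^k(S_{(y,t)})=0$ for all $k\geq0$.
\end{itemize}
\end{proposition}

\begin{proof}
For $p\in\Crit(y,t)$ the foot $y+tp$ lies in $K$, so
\begin{equation}\label{eq:foot}
f_y(u)\geq t\ip pu\qquad\text{for all }u\in\Sph.
\end{equation}
Hence a negative critical value is the minimum of $f_y$, and is attained at a single point.

(a) A unit vector in the convex hull of a subset of $\Sph$ belongs to that subset. The two critical sets are disjoint, so $|x|<1$. Then $\Crit(y,t_1)$ has at least two points, whence $t_1\geq0$. Suppose $t_1=0$. By~\eqref{eq:foot} we have $\ip pq\leq0$ for all $p\in\Crit(y,0)$ and $q\in\Crit(y,t_2)$, so $x=0$. But a point $o\in\Int K$ satisfies $\ip{o-y}{p}<0$ for all $p\in\Crit(y,0)$, so $\ip{o-y}{x}<0$. This is a contradiction.

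(b) Let $t'\geq0$ be a critical value with foot $x=y+t'u$. For $x'\in K$,
\[
|x'-y|^2=|x'-x|^2+2t'\ip{x'-x}{u}+t'^2\leq\Delta^2+t'^2,
\]
so $t'\geq\theta(y)$. The only possible critical value below $\theta(y)$ is therefore a negative minimum. So $S_{(y,t)}$ is empty or has the cohomology of a point.
\end{proof}

\section{Persistent Homology as a sheaf}

When $N(y)<\infty$, the spaces $\rH^k(S_{(y,t)})$ change at finitely many values of $t$. They are finite dimensional, because for non-critical $t$ the compact set $S_{(y,t)}$ is a neighborhood retract in $\Sph$. With their restriction maps they decompose into finitely many interval modules, which form the \emph{barcode} of $f_y$. There is one bar $(-\infty,\min f_y)$ in degree $-1$ and one bar $[\max f_y,\infty)$ in degree $d$. All other bars are bounded intervals $[b,e)$, in degrees $0,\dots,d-1$.

\begin{definition}
Let $0\leq j\leq d$. The barcode of $f_y$ has a \emph{$j$-junction} at $t$ if a bar of degree $j-1$ ends at $t$ and a bar of degree $j$ begins at $t$.
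\end{definition}

To treat all $y$ together we use complexes of sheaves of $\Bbbk$-vector spaces. Let $\pi:\Sph\times X\to X$ be the projection. For a closed set $Z\subseteq\Sph\times X$, let $F_Z$ be the cone of $\Bbbk_X\to R\pi_*\Bbbk_Z$. We form it with functorial flabby resolutions, so that it is contravariant in $Z$. By proper base change its formation commutes with pull-back, and the stalk of its cohomology sheaf $\sH^k(F_Z)$ at $z$ is $\rH^k$ of the fiber of $Z$ over $z$. From now on
\[
Z=\{(u,z)\mid u\in S_z\},\qquad F=F_Z.
\]
The truncations $\tau^{\geq j}F$ and $\tau^{<j}F$ retain the cohomology in the indicated degrees.

The \emph{microsupport} $\MS(G)$ of a bounded complex $G$ on a manifold is a closed conic subset of the cotangent bundle, invariant under shifts of $G$. We write $\MS_z(G)$ for its fiber at $z$. We use only the following properties, taken from Corollary~3.5.5 and Propositions~5.1.3, 5.2.3, 5.4.4, 5.4.5 and~5.4.14 of \citet{ks}.

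\begin{proposition}[Kashiwara and Schapira]\label{prop:ks}
\leavevmode
\begin{itemize}
\item[(a)] The microsupport is local. In a distinguished triangle, the microsupport of each term is contained in the union of the other two. It lies in the zero section exactly when the cohomology sheaves are locally constant.
\item[(b)] If $\varphi$ is a submersion, then $\MS(\varphi^{-1}G)$ consists of the pull-backs of the covectors in $\MS(G)$.
\item[(c)] If a smooth map $\varphi$ is proper on the support of $G$, then each covector of $\MS(R\varphi_*G)$ pulls back, at some point of the fiber, to a covector of $\MS(G)$.
\item[(d)] If $\MS(G)\cap\MS(G')$ lies in the zero section, then $\MS(\RHom(G,G'))$ is contained in the fiberwise difference $\MS(G')-\MS(G)$.
\item[(e)] Let $P$ be a manifold, $\Gamma\subseteq X^*$ a closed convex cone, and $\Gamma^\circ\subseteq X$ the cone on which all elements of $\Gamma$ are non-negative. Give $P\times X$ the coarser topology whose closed sets are the closed sets stable under translation by $\Gamma^\circ$. Then $\MS(G)\subseteq T^*P\times X\times\Gamma$ if and only if $G$ is isomorphic to the pull-back of a complex for this topology.
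\end{itemize}
\end{proposition}

The condition in (e) holds for the constant sheaf on a closed set stable under $\Gamma^\circ$. It is preserved by truncations, since pull-back is exact. It is then also preserved by kernels, cokernels and images of morphisms of sheaves, by (a) applied to the cone of the morphism.

For a closed set $D\subseteq\Sph$ let $\Gamma_D\subseteq X^*=\R^n\times\R$ be the convex cone generated by $D\times\{1\}$, with $\Gamma_\emptyset=\{0\}$. Then $w\in\Gamma_D^\circ$ means that $\ell_w\geq0$ on $D$. We call a covector \emph{extreme} if it equals $\sigma(u,1)$ with $\sigma\geq0$ and $|u|=1$.

\begin{proposition}\label{prop:ss}
Let $z=(y,t)\in X$ and $0\leq j\leq d$.
\begin{itemize}
\item[(a)] Every covector of $\MS_z(F)$ is extreme.
\item[(b)] $\MS_z(\tau^{\geq j}F)\subseteq\Gamma_{\Crit(z)}$.
\item[(c)] If $N(y)<\infty$, $t>0$, and the barcode of $f_y$ has no $j$-junction at $t$, then every covector of $\MS_z(\tau^{\geq j}F)$ is extreme.
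\end{itemize}
\end{proposition}

\begin{proof}
(a) Over the interior of a spherical cap $D$ the set $Z$ is stable under $\Gamma_D^\circ$. Apply Proposition~\ref{prop:ks}(e) and shrink $D$ to a point $u$. This shows that the $X$-component of any covector of $\MS(\Bbbk_Z)$ above $u$ is a non-negative multiple of $(u,1)$. The claim follows from Proposition~\ref{prop:ks}(c) and~(a).

(b) Let $D$ be a closed neighborhood of $\Crit(z)$. Take $\chi$ supported in $D$ and $\varepsilon$ as in Proposition~\ref{prop:stability}. Put $\lambda(s)=\max(-\varepsilon,\min(s,\varepsilon))$ and
\[
Z'=\big\{(u,z+w)\mid f_y(u)-t\leq\chi(u)\,\lambda(\ell_w(u))\big\},\qquad F'=F_{Z'}.
\]
By Proposition~\ref{prop:stability}, the restrictions $F\to F_{Z\cap Z'}\leftarrow F'$ are isomorphisms on stalks near $z$. So we may replace $F$ by $F'$. The set $Z'$ is stable under $\Gamma_D^\circ$. Hence $F'$, and with it $\tau^{\geq j}F'$, has microsupport in $X\times\Gamma_D$. Now let $D$ shrink to $\Crit(z)$.

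(c) Here $\Crit(z)$ is finite, and by (b) we may assume it is non-empty. In the construction above take for $D$ a union of disjoint closed caps $D_a$, one around each point of $\Crit(z)$. Take $\varepsilon$ so small that $t$ is the only critical value in $[t-\varepsilon,t+\varepsilon]$. Call a complex \emph{good} if its microsupport lies in $X\times\bigcup_a\Gamma_{D_a}$. Since the caps can be arbitrarily small, it suffices to show that $\tau^{\geq j}F'$ is good.

Every fiber of $Z'$ lies between $A^-=\{f_y-t\leq-\varepsilon\chi\}$ and $A^+=\{f_y-t\leq\varepsilon\chi\}$. By Proposition~\ref{prop:stability}, the first and last inclusions in
\begin{equation}\label{eq:sandwich}
S_{(y,t-\varepsilon)}\subseteq A^-\subseteq A^+\subseteq S_{(y,t+\varepsilon)}
\end{equation}
are homotopy equivalences. The inclusion $A^-\times X\subseteq Z'$ gives a distinguished triangle
\[
G\longrightarrow F'\longrightarrow C\xrightarrow{\ +1\ },\qquad
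G=R\pi_*\Bbbk_{Z'\setminus(A^-\times X)},\quad C=F_{A^-\times X},
\]
in which $C$ is constant. As $A^+\setminus A^-\subseteq D$, we have $G=\bigoplus_aG_a$, where $G_a[1]$ is the cone of
\[
R\pi_*\Bbbk_{Z'\cap(D_a\times X)}\longrightarrow R\pi_*\Bbbk_{(A^-\cap D_a)\times X}.
\]
Both closed sets here are stable under $\Gamma_{D_a}^\circ$, so $\MS(G_a)\subseteq X\times\Gamma_{D_a}$. It follows that $F'$ and $\tau^{<j}G=\bigoplus_a\tau^{<j}G_a$ are good.

Let $\partial:\sH^{j-1}(C)\to\sH^j(G)$ be the connecting morphism. By naturality for the inclusion $Z'\subseteq A^+\times X$, it factors as
\[
\rH^{j-1}(A^-)\xrightarrow{\ \partial_0\ }\mathrm H^j(A^+,A^-)=\bigoplus_aV_a\xrightarrow{\ \oplus_a\rho_a\ }\bigoplus_a\sH^j(G_a).
\]
Here $V_a=\mathrm H^j(A^+\cap D_a,A^-\cap D_a)$, vector spaces are regarded as constant sheaves, and $\partial_0$ is the coboundary of the pair $(A^+,A^-)$. Since there is no $j$-junction at $t$, one of two cases occurs, and we read it through~\eqref{eq:sandwich}.
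\begin{itemize}
\item No bar of degree $j-1$ ends at $t$. Then $\rH^{j-1}(A^+)\to\rH^{j-1}(A^-)$ is onto, so $\partial_0=0$ and $\operatorname{im}\partial=0$.
\item No bar of degree $j$ begins at $t$. Then $\rH^{j}(A^+)\to\rH^{j}(A^-)$ is injective, so $\partial_0$ is onto and $\operatorname{im}\partial=\bigoplus_a\operatorname{im}\rho_a$.
\end{itemize}
Each $\operatorname{im}\rho_a$ has microsupport in $X\times\Gamma_{D_a}$, by the observation following Proposition~\ref{prop:ks}. In both cases $\operatorname{im}\partial$ is therefore good, and hence so is $\ker\partial$.

By the long exact sequences and the five lemma, the cone of $\tau^{<j}G\to\tau^{<j}F'$ has cohomology sheaves $\sH^k(C)$ for $k<j-1$, $\ker\partial$ for $k=j-1$, and $0$ for $k\geq j$. These sheaves are good, so the cone is good. Hence $\tau^{<j}F'$ is good, and so is $\tau^{\geq j}F'$.
\end{proof}

\section{Finding two junctions in the same barcode}

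For $0\leq i\leq d$, let $\Lambda_i\subseteq\R^n$ be the closure of the set of points $y$ such that $\rH^k(S_{(y,t)})\neq0$ for some $t$ and some $0\leq k<i$. In particular $\Lambda_0=\emptyset$.

\begin{theorem}\label{thm:main}
Let $0\leq i<j\leq d$, and assume that $\rH^k(S_z)\neq0$ for some $z\in X$ and some $i\leq k<j$. Then there exist $y\in\Int K\cup\Lambda_i$ and $0<t_1<t_2$ such that
\[
\conv\Crit(y,t_1)\cap\conv\Crit(y,t_2)\neq\emptyset
\]
and one of the following holds:
\begin{itemize}
\item $N(y)=\infty$; or
\item the barcode of $f_y$ has an $i$-junction at $t_1$, and an $i$-junction or a $j$-junction at $t_2$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $Q=\tau^{\geq i}F$ and $M=\tau^{<j}Q$. There is a distinguished triangle
\begin{equation}\label{eq:triangle}
M\longrightarrow\tau^{\geq i}F\longrightarrow\tau^{\geq j}F\xrightarrow{\ +1\ }.
\end{equation}
By Proposition~\ref{prop:ss}(b), both $\MS_z(Q)$ and $\MS_z(M)$ lie in $\Gamma_{\Crit(z)}$ for every $z$. We claim that there are $x,y\in\R^n$ and $t_1<t_2$ with
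\begin{equation}\label{eq:common}
(x,1)\in\MS_{(y,t_1)}(Q)\cap\MS_{(y,t_2)}(M).
\end{equation}

Suppose not. On $X\times(0,\infty)$ consider the submersions
\[
\alpha(y,t,c)=(y,t),\qquad\beta(y,t,c)=(y,t+c),\qquad\gamma(y,t,c)=c,
\]
and the complex $E=\RHom(\beta^{-1}M,\alpha^{-1}Q)$. Covectors of $\MS(\alpha^{-1}Q)$ have the form $\sigma_1(x_1,1,0)$, and those of $\MS(\beta^{-1}M)$ have the form $\sigma_2(x_2,1,1)$, with $\sigma_1,\sigma_2\geq0$. Two such covectors agree only if they vanish. By Proposition~\ref{prop:ks}(d), every covector of $\MS(E)$ is thus a difference
\[
(\sigma_1x_1-\sigma_2x_2,\ \sigma_1-\sigma_2,\ -\sigma_2).
\]
If this were a non-zero multiple of $dc$, we would have $\sigma_1=\sigma_2>0$ and $x_1=x_2$, which gives~\eqref{eq:common}. So $\MS(E)$ contains no non-zero multiple of $dc$.

By Proposition~\ref{prop:convex}(b), $Q$ vanishes on $\{t<\theta(y)\}$. The complex $M$ vanishes on $\{t>m(y)\}$, because there $S_{(y,t)}=\Sph$ and $j\leq d$. Hence $E$ is supported in
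\[
\{(y,t,c)\mid\theta(y)\leq t,\ \ t+c\leq m(y)\}.
\]
By~\eqref{eq:window}, on this set $c\leq\Delta$ and $m(y)\leq\Delta^2/c$. So $\gamma$ is proper on the support of $E$. By Proposition~\ref{prop:ks}(c) and~(a), the cohomology sheaves of $R\gamma_*E$ are locally constant on $(0,\infty)$. They vanish for $c>\Delta$, hence everywhere. Therefore
\[
\operatorname{Hom}(\beta^{-1}M,\alpha^{-1}Q)=\mathrm H^0\big((0,\infty);R\gamma_*E\big)=0.
\]

The inclusions $S_{(y,t)}\subseteq S_{(y,t+c)}$ induce a morphism $\beta^{-1}F\to\alpha^{-1}F$. Truncating it and composing with $\beta^{-1}M\to\beta^{-1}Q$, we get a morphism $\beta^{-1}M\to\alpha^{-1}Q$, which must be zero. On stalks, in each degree $i\leq k<j$, it is the restriction map $\rH^k(S_{(y,t+c)})\to\rH^k(S_{(y,t)})$. These maps thus vanish for all $y$, $t$ and $c>0$. By~\eqref{eq:cont} we get $\rH^k(S_z)=0$ for all $z$ and all $i\leq k<j$, contrary to the assumption. This proves the claim.

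Now fix $x,y,t_1,t_2$ as in~\eqref{eq:common}. The point $x$ lies in both convex hulls, so $|x|<1$ and $t_1>0$ by Proposition~\ref{prop:convex}(a). In particular $(x,1)$ is not extreme. If $N(y)<\infty$, Proposition~\ref{prop:ss}(c) gives an $i$-junction at $t_1$. Together with~\eqref{eq:triangle}, it also gives an $i$-junction or a $j$-junction at $t_2$.

It remains to locate $y$. By Proposition~\ref{prop:ss}(a) the covector $(x,1)$ is not in $\MS_{(y,t_1)}(F)$, so it is in $\MS_{(y,t_1)}(\tau^{<i}F)$. Over $(\R^n\setminus\Lambda_i)\times\R$ the only non-zero cohomology sheaf of $\tau^{<i}F$ is $\sH^{-1}(F)$. That sheaf is constant below the graph of $y\mapsto\min f_y$ and zero above it. So if $y\notin\Lambda_i$, then $\min f_y=t_1>0$, that is, $y\in\Int K$.
\end{proof}

\section{Counting concurrent normals}

A degenerate critical point can carry several endpoints of bars. To pass from bars to distinct normals we move $y$ slightly.

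\begin{proposition}\label{prop:count}
Assume that $N(y_0)<\infty$ and that the barcode of $f_{y_0}$ has at least $b$ bounded bars. Then $N(y)\geq2b+2$ for almost every $y$ in a neighborhood of $y_0$.
\end{proposition}

\begin{proof}
As in \citet{heil85} we pass to a parallel body $L=K+rB$, where $B$ is the unit ball. We take $r>0$ so large that $y_0\in\Int L$. The boundary $\partial L$ is $C^1$ and its outer unit normal $\nu$ is Lipschitz. For $y\in\Int L$, define the $C^1$ function $\varrho_y:\Sph\to(0,\infty)$ by $y+\varrho_y(e)e\in\partial L$. Its gradient is
\begin{equation}\label{eq:gradient}
\nabla\varrho_y(e)=\varrho_y(e)\Big(e-\frac{\nu(x)}{\ip{\nu(x)}{e}}\Big),\qquad x=y+\varrho_y(e)e.
\end{equation}
If it vanishes, then $e=\nu(x)$, and $e$ is a critical point of $f_y$ with foot $x-re$. So for $y\notin\partial K$ the function $\varrho_y$ has at most $N(y)$ critical points.

We first compare barcodes. For $s>0$ consider the open set
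\[
W_s=\{(u,e)\in\Sph\times\Sph\mid s\ip eu>f_{y_0}(u)+r\}.
\]
The function $f_{y_0}+r$ is positive and is the support function of $L-y_0$. So $W_s$ increases with $s$, and its two projections have images $\{f_{y_0}<s-r\}$ and $\{\varrho_{y_0}<s\}$. Each fiber of either projection is the trace on $\Sph$ of an open convex cone not containing $0$. A partition of unity therefore gives a section, and normalized segments deform $W_s$ onto it. Both projections are thus homotopy equivalences onto their images, compatibly with increasing $s$. Hence $\varrho_{y_0}$ has the bars of $f_{y_0}$, shifted by $r$.

By the stability of barcodes \citep{ceh,ccggo}, every smooth Morse function on $\Sph$ that is uniformly close enough to $\varrho_{y_0}$ has at least $b$ bounded bars. The critical values of a Morse function, counted with multiplicity, are the finite endpoints of its bars \citep{barannikov}. Such a function therefore has at least $2b+2$ critical points. Since $\varrho_y\to\varrho_{y_0}$ uniformly as $y\to y_0$, it remains to show that, for almost every $y\in\Int L$, the function $\varrho_y$ is a uniform limit of smooth Morse functions with the same critical points.

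The map $\Psi:\partial L\times\R\to\R^n$, $\Psi(x,s)=x-s\nu(x)$, is locally Lipschitz. By Rademacher's theorem and the area formula \citep[3.1.6 and 3.2.3]{federer}, for almost every $y$ it is differentiable with invertible differential at every point of $\Psi^{-1}(y)$. Fix such a $y$. Let $e$ be a critical point of $\varrho_y$, and put $s=\varrho_y(e)$ and $x=y+se$, so that $\Psi(x,s)=y$. By~\eqref{eq:gradient}, $\nabla\varrho_y$ is differentiable at $e$, with invertible derivative $s(\mathrm{Id}-s\,d\nu_x)$. In a smooth chart centred at $e$ we can thus write
\[
\varrho_y(\xi)=s+q(\xi)+\eta(\xi),\qquad \eta(\xi)=o(|\xi|^2),\quad\nabla\eta(\xi)=o(|\xi|),
\]
where $q$ is a non-degenerate quadratic form. In particular the critical points are isolated, hence finite in number.

Replace $\eta(\xi)$ by $\zeta(\xi/\delta)\eta(\xi)$, where $\zeta$ is smooth, vanishes near $0$ and equals $1$ outside the unit ball. For small $\delta$ this creates no new critical point. The resulting function is quadratic near each critical point, and its gradient is bounded away from zero elsewhere. A close smooth $C^1$ approximation which leaves it unchanged near the critical points is the required Morse function.
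\end{proof}

\begin{theorem}\label{thm:eight}
Let $n\geq4$. Every convex body $K\subseteq\R^n$ has an interior point $y$ with $N(y)\geq8$. In particular the concurrent normals conjecture holds for all convex bodies in $\R^4$.
\end{theorem}

\begin{proof}
We may assume that $N$ is finite on $\Int K$. Let $z=(y_0,t_0)$ consist of the centre and radius of a largest ball contained in $K$. Then $S_z=\Crit(z)$ is the set of directions in which this ball touches $\partial K$. This set is finite. It has at least two points, since otherwise the ball could be moved and enlarged. So $\rH^0(S_z)\neq0$.

Theorem~\ref{thm:main} with $(i,j)=(0,2)$ gives a point $y\in\Int K$ and levels $t_1<t_2$. A $0$-junction can only occur at $\min f_y$, so there is a $0$-junction at $t_1$ and a $2$-junction at $t_2$. Thus $f_y$ has bars of degrees $0$, $1$ and $2$. They are bounded because $d\geq3$. Proposition~\ref{prop:count} with $b=3$ concludes the proof.
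\end{proof}

\begin{theorem}\label{thm:ten}
Let $n\geq5$. For every convex body $K\subseteq\R^n$ there is a point $y\in\R^n$ with $N(y)\geq10$. If $\Lambda_1\subseteq\Int K$, then $y$ can be taken in $\Int K$.
\end{theorem}

\begin{proof}
We may again assume that $N$ is finite on $\Int K$. The previous proof then provides a bar of degree $1$, so Theorem~\ref{thm:main} applies with $(i,j)=(1,3)$. It gives a point $y\in\Int K\cup\Lambda_1$ and levels $t_1<t_2$. If $N(y)=\infty$ we are done.

Otherwise a bar of degree $0$ ends at $t_1$ and a bar of degree $1$ begins there. A $1$-junction at $t_2$ provides two further bars of degrees $0$ and $1$, different from the first two because $t_2\neq t_1$. A $3$-junction at $t_2$ provides bars of degrees $2$ and $3$. In either case $f_y$ has four bars, which are bounded because $d\geq4$. Proposition~\ref{prop:count} with $b=4$ gives points arbitrarily close to $y$ at which $N\geq10$.
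\end{proof}

When $\partial K$ is $C^2$ we write $\nu(x)$ for its outer unit normal and $\kappa(x)$ for its largest principal curvature. The \emph{nearest centre of curvature} at $x$ is $x-\nu(x)/\kappa(x)$.

\begin{corollary}\label{cor:inside}
Let $n\geq5$. Assume that $\partial K$ is $C^2$, that $\kappa>0$, and that all nearest centres of curvature lie in $\Int K$. Then $N(y)\geq10$ for some $y\in\Int K$. In particular the concurrent normals conjecture holds for such bodies in $\R^5$.
\end{corollary}

\begin{proof}
We show that $\Lambda_1\subseteq\Int K$. Let $u$ be a local minimum of $f_y$ with value $t>0$ and foot $x$. The ball of centre $y$ and radius $t$ lies in every supporting half-space of $K$ whose normal is close to $u$. Near $x$ it is therefore contained in $K$, whence $t\leq1/\kappa(x)$.

Suppose some $S_{(y,s)}$ is disconnected. Then $f_y$ has two local minima. By~\eqref{eq:foot} at least one has a non-negative value, so $y\in K$ by the preceding paragraph. Both values are then non-negative. Thus $y=x-t\nu(x)$ for two different pairs $(x,t)$ with $0\leq t\leq1/\kappa(x)$. Since $\partial K$ is $C^2$, the map $(x,t)\mapsto x-t\nu(x)$ is injective on $\partial K\times[0,\delta]$ for some $\delta>0$. Hence $y$ belongs to
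\[
\{x-t\nu(x)\mid x\in\partial K,\ \delta\leq t\leq1/\kappa(x)\}.
\]
This is a compact subset of $\Int K$, so it contains $\Lambda_1$.
\end{proof}

\begin{remark}
By Blaschke's rolling theorem, the hypothesis of Corollary~\ref{cor:inside} holds whenever $\max\kappa<2\min\kappa$. For an arbitrary $K$ with $n\geq5$, Theorem~\ref{thm:ten} also gives an interior point on ten normals for every sufficiently large parallel body $K+rB$, since the normals of $K$ are normals of $K+rB$.
\end{remark}

\begin{remark}
Ellipsoids with distinct axes show that Theorem~\ref{thm:eight} is sharp for $n=4$ and that Theorem~\ref{thm:ten} is sharp for $n=5$. We do not know whether the point in Theorem~\ref{thm:ten} can always be taken in $\Int K$. The method yields two junctions, hence four bars, and so gives no more than ten normals when $n\geq6$.
\end{remark}

\end{document}
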